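\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\HH{\mathbb{H}}
\def\E{\mathbb{E}}
\def\mm{\mathfrak{m}}
\def\bb{\mathbf{b}}
\def\vol{\mathrm{vol}}

\title[Square-root cancellation for horocycle flows]{Square-Root Cancellation for Horocycle Flows and Their Time-Changes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove optimal uniform bounds on twisted ergodic integrals for almost every smooth time-change of the horocycle flow of any compact hyperbolic surface: along every orbit and at every non-zero frequency they are $O(T^{1/2+\epsilon})$ for all $\epsilon>0$. For any given $\epsilon$, we prove the same bound for the classical horocycle flow on almost every surface of large systole, and on a Weil--Petersson random surface with probability tending to one with the genus. We then derive bounds on sparse ergodic sums. In particular, for almost every time-change all orbits equidistribute, at a polynomial rate, along the primes and along polynomials of every degree.
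\end{abstract}

\maketitle

\section{Introduction}

The horocycle flow $\{h_t\}$ of a compact hyperbolic surface is the basic model for the quantitative study of parabolic dynamics. It is uniquely ergodic \cite{Fu} and has countable Lebesgue spectrum \cite{Pa}. The size of its ergodic integrals was found by M.~Burger \cite{Bur}, and their asymptotics by L.~Flaminio, G.~Forni and A.~Bufetov \cite{FlaFo}, \cite{BuFo}. Much of this picture extends to a smooth time-change $\{h^\alpha_t\}$. B.~Marcus \cite{Ma} proved mixing. Forni and C.~Ulcigrai \cite{FU} obtained rates of equidistribution and of mixing, and showed that the maximal spectral type is Lebesgue. The multiplicity is countable by the work of B.~Fayad, Forni and A.~Kanigowski \cite{FFK}.

Far less is understood about the \emph{twisted} ergodic integrals
$$
\int_0^T e^{i\lambda t} f(h^\alpha_t x)\,dt\,,\qquad \lambda\neq0\,.
$$
Spectral theory suggests the size $T^{1/2}$. Forni and Ulcigrai \cite[\S5]{FU} point out that the optimal bound \emph{uniform in $x$} is unknown, with or without a time-change. For the classical flow A.~Venkatesh \cite{Ve} obtained a power saving, J.~Tanis and P.~Vishe \cite{TV} the exponent $8/9$, and Flaminio, Forni and Tanis \cite{FFT} the bound $T^{5/6}\log^{1/2}T$, which is the best published one that we know of. As explained in \cite{FFT}, the exponent $5/6$ corresponds to A.~Good's bound on Fourier coefficients of cusp forms. The exponent $1/2$ corresponds in the same way to the Ramanujan--Petersson bound.

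A main motivation for these works is the question of N.~Shah \cite{Sh} and G.~Margulis \cite{Mar} whether every orbit equidistributes at polynomial and at prime times. Almost every orbit is covered by J.~Bourgain's ergodic theorems \cite{Bo}. For all orbits, \cite{FFT} treats the times $n^{1+\delta}$ with $\delta<1/13$, and Forni, Kanigowski and M.~Radziwi\l\l\ \cite{FKR} treat products of two primes on arithmetic surfaces. See \cite{SU}, \cite{KR} for density results in the non-compact case.

In this paper we reach the exponent $1/2$. On every compact surface, for almost every smooth time-change, twisted integrals are $O(T^{1/2+\epsilon})$ for all $\epsilon>0$ and all $\lambda\ne0$, uniformly in $x$ (Theorem~\ref{thm:tc}, in Section~\ref{sec:tc}). For each $\epsilon>0$ the same bound holds for the classical flow on almost every surface of large systole, and on most surfaces of large genus (Theorem~\ref{thm:cl}, in Section~\ref{sec:cl}). In both settings we then bound ergodic sums along any prescribed sequence of polynomial growth (Theorem~\ref{thm:sparse} and Corollary~\ref{cor}, in Section~\ref{sec:sparse}). For almost every time-change this answers the question of Shah and Margulis for all degrees at once.

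Our guiding idea is to take moments with respect to the flow, rather than the initial point. A square-root bound on a very high moment absorbs the supremum over $x$. A time-change shifts the point at time $t$ along its orbit, by an amount whose gradient in the parameters is a vector $B(t)$. A deformation of the hyperbolic metric acts on a long horocycle essentially as a time-change, so it also defines such a curve $B$. The moments are governed by the approximate linear relations among the points of the curve. The key step is a \emph{differencing argument}, which shows that at each scale the points of such a relation are either nearly fixed or paired with each other. This argument needs only a qualitative non-vanishing statement: for the cocycles of \cite{BuFo} in the first setting, and for Poincar\'e series in the second.

Several ideas are borrowed. The use of high moments to bound oscillatory integrals with a Gaussian phase goes back to J.-P.~Kahane \cite{Ka}; see also \cite{Be}, \cite{GG}. Induction on scales for square functions is modelled on decoupling theory \cite{PS}, \cite{BD}. The differential equation in \S\ref{sub:lower} is M.~Ratner's \cite{Ra}, and was applied to ergodic integrals by D.~Ravotti \cite{Rav}.

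Let us stress that we do not exhibit a specific time-change or surface. Moreover, for the classical flow the set of surfaces depends on $\epsilon$, so we do not obtain all $\epsilon>0$ on a single surface.

\subsubsection*{Structure of the paper}
Section~\ref{sec:def} contains the definitions, and Section~\ref{sec:res} the combinatorial argument common to both settings. We treat time-changes in Section~\ref{sec:tc} and the classical flow in Section~\ref{sec:cl}. These two sections are independent of each other. Sparse sums are estimated in Section~\ref{sec:sparse}.

\section{Time-changes and typical surfaces}\label{sec:def}

Let $G=PSL(2,\R)$ act on the upper half-plane $\HH$. Let $n(t)$ and $a(y)$ be the maps $z\mapsto z+t$ and $z\mapsto yz$, so that $a(y)n(t)=n(yt)a(y)$. Let $U$, $X$, $V$ be the generators of $\{n(t)\}$, of $\{a(e^t)\}$ and of the opposite unipotent group. For a torsion-free cocompact lattice $\Gamma$, put $S=\Gamma\backslash\HH$, $M=\Gamma\backslash G$ and $h_tx=x\,n(t)$. Functions on $S$ are lifted to $M$ by $\Gamma g\mapsto\Gamma g(i)$. The norm of the Sobolev space $W^r(M)$ is $\Vert\cdot\Vert_r$. The symbol $\lesssim$ denotes an inequality up to a constant factor.

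Let $\mu_0$ be the first positive eigenvalue of the Laplacian of $S$, and let
$$
\nu_0:=\sqrt{\max\{0,1-4\mu_0\}}\,,\qquad \kappa:=(1-\nu_0)/2\in(0,1/2]\,.
$$
By \cite{Bur} and \cite[Theorem 1.5]{FlaFo}, for $F\in W^4(M)$ of zero average and all $(x,t)\in M\times\R$,
\begin{equation}\label{eq:burger}
\Big|\int_0^tF(h_ux)\,du\Big|\lesssim\Vert F\Vert_4\,|t|^{1-\kappa}\log(2+|t|)\,.
\end{equation}

For a continuous real function $\alpha$ on $M$ put $\tau(x,t):=\int_0^t\alpha(h_ux)\,du$. If $\alpha$ is smooth and positive, the time-change $\{h_t^\alpha\}$ is the flow of $U/\alpha$. It preserves $\vol_\alpha:=\alpha\,\vol$ and satisfies $h^\alpha_{\tau(x,t)}x=h_tx$. Hence, for any interval $J$,
\begin{equation}\label{eq:change}
\int_{\tau(x,J)}f(h^\alpha_ux)\,w(u)\,du=\int_J(\alpha f)(h_tx)\,w(\tau(x,t))\,dt\,.
\end{equation}

Let $\{e_m\}$ be a real orthonormal eigenbasis of the Laplacian of $S$. Fix any sequence $\{\psi_m\}$ of smooth real functions on $M$ whose linear span contains all the functions $e_m$ and $Xe_m$, and such that $\sum_m\Vert\psi_m\Vert_{C^r}<\infty$ for all $r$. Let
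$$
\varphi:=\sum_mZ_m\psi_m\,,
$$
where the $Z_m$ are independent standard Gaussian variables. Then $\varphi$ is almost surely smooth, and $\Vert\varphi\Vert_\infty$ has moments of all orders. The $\psi_m$ can be chosen so that the law of $\varphi$ has full support in $C^\infty(M,\R)$.

\begin{defn}
A property holds for \emph{almost every time-change} if the following is true for every $\alpha_0\in C^\infty(M,\R)$ and every $d\ge1$. Let $\varphi_1,\dots,\varphi_d$ be independent copies of $\varphi$. Then, almost surely, the property holds for every positive function of the form
$$
\alpha_s=\alpha_0+s_1\varphi_1+\dots+s_d\varphi_d\,,\qquad s\in\R^d\setminus\{0\}\,.
$$
\end{defn}

This is a strong form of prevalence \cite{HSY}. For instance, on almost every line through $\alpha_0=1$, the classical flow is the only possible exception.

\begin{defn}
The surface $S$ is \emph{$(\rho_0,\rho)$-tame} if all its closed geodesics are longer than $\rho_0$ and if, for every $z\in\HH$, the elements $\gamma\in\Gamma$ with $\mathrm{dist}(z,\gamma z)\le\rho$ lie in a cyclic group. A property holds for \emph{typical surfaces} if for every $\rho_0>0$ there is $\rho$ such that, in every genus, it holds for Lebesgue almost every $(\rho_0,\rho)$-tame surface in Teichm\"uller space.
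\end{defn}

Tameness is an open condition. A property of typical surfaces holds for almost every surface of sufficiently large systole. It also holds with Weil--Petersson probability tending to $1$ as the genus $\mathbf g$ tends to infinity. Indeed, for small $\rho_0$ the probability of a closed geodesic of length at most $\rho_0$ is $O(\rho_0^2)$, uniformly for large $\mathbf g$ \cite{Mi}. For fixed $\rho$ the second condition holds with probability tending to $1$ \cite{MT}.

Finally, we describe the twists. For an integer $T\ge2$ and $L\in[1/T,T]$, a \emph{$(T,L)$-weight} is a function
$$
w(u)=\int e^{i\lambda u}\,d\sigma(\lambda)\,,
$$
where $\sigma$ is a complex measure on $\{1\le|L\lambda|\le16\}$ of total variation at most $T$. We regard $L$ as part of the datum. A \emph{family of weights} is a sequence $(\mathcal W_T)_{T\ge2}$, where $\mathcal W_T$ is a set of at most $T$ such weights.

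\section{Resonances}\label{sec:res}

Let $q\ge2$ be even, let $R\ge1$, and let $B$ be a map from $\R$ to a real Hilbert space. A point $t\in\R^q$ is \emph{resonant} if there are real numbers $\lambda_j$ with
$$
1\le|\lambda_j|\le16\qquad\text{and}\qquad\Big|\sum_{j=1}^q\lambda_jB(t_j)\Big|\le R\,.
$$
A \emph{box} is a product of $q$ closed intervals of equal length. It is resonant if it contains a resonant point. In both settings we shall prove the following inequality, for a suitable length $\ell$. If $I$ runs over $N$ consecutive intervals of length $\ell$, and $p_I\ge0$, then
\begin{equation}\label{eq:count}
\sum_{I_1\times\dots\times I_q\text{ resonant}}p_{I_1}\cdots p_{I_q}\lesssim N^2\Big(\sum_Ip_I^2\Big)^{q/2}.
\end{equation}
What matters is that the power of $N$ does not depend on $q$. For bounded random variables $Y_I$, expansion of the $q$-th power then gives
\begin{equation}\label{eq:square}
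\E\Big|\sum_IY_I\Big|^q\lesssim N^2\,\E\Big(\sum_I|Y_I|^2\Big)^{q/2}+\sum_{\text{non-resonant}}\big|\E\,Y_{I_1}\overline{Y_{I_2}}\cdots Y_{I_{q-1}}\overline{Y_{I_q}}\big|\,.
\end{equation}

Let $\xi_1,\dots,\xi_q$ be $K$-bi-Lipschitz maps from $[0,1]$ to a metric space, and let $\mathcal G\subset\{1,\dots,q\}$. A finite sequence $s^1,s^2,\dots$ in $[0,1]^q$ is \emph{$\delta$-free} if for every $k$ there is $j\in\mathcal G$ such that
$$
\mathrm{dist}\big(\xi_j(s^k_j),\xi_{j'}(s^{k'}_{j'})\big)\ge\delta\qquad\text{for all }(j',k')\neq(j,k)\text{ with }k'\le k\,.
$$
Divide $[0,1]^q$ into $\Lambda^q$ equal closed cubes, indexed by $m\in\{1,\dots,\Lambda\}^q$.

\begin{lemma}\label{lem:pair}
Suppose that $\mathcal Z\subset[0,1]^q$ contains no $(1/\Lambda)$-free sequence of length $3q+1$. Then for all non-negative functions $p_j$ on $\{1,\dots,\Lambda\}$,
\begin{equation}\label{eq:pair}
\sum_{\text{cubes $m$ meeting }\mathcal Z}\ \prod_jp_j(m_j)\le C(q,K)\prod_{j\in\mathcal G}\Vert p_j\Vert_{\ell^2}\prod_{j\notin\mathcal G}\Vert p_j\Vert_{\ell^1}\,.
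\end{equation}
The constant does not depend on $\Lambda$.
\end{lemma}

\begin{proof}
Take a free sequence $(s^k)$ in $\mathcal Z$ of maximal length, possibly empty. The set $\mathcal X$ of the points $\xi_j(s^k_j)$ has at most $3q^2$ elements. By maximality, for every $s\in\mathcal Z$ and $j\in\mathcal G$, the point $\xi_j(s_j)$ is within $1/\Lambda$ of $\mathcal X$ or of some $\xi_{j'}(s_{j'})$ with $j'\ne j$.

Consider the $q\Lambda$ labelled subarcs obtained by dividing the domain of each $\xi_j$ into $\Lambda$ equal parts. Call two of them adjacent if they are within $1/\Lambda$ of each other, and mark those within $1/\Lambda$ of $\mathcal X$. The number of marked subarcs, and the number of neighbours of any subarc, are bounded in terms of $q$ and $K$.

Fix the indices $m_j$ with $j\notin\mathcal G$, and mark the neighbours of the corresponding subarcs as well. It suffices to bound the remaining sum by a constant times $\prod_{j\in\mathcal G}\Vert p_j\Vert_{\ell^2}$. Split this sum according to the adjacency graph which $m$ induces on $\mathcal G$. Each part is at most a product of sums, one for each connected component. An isolated vertex $j$ must be marked, so it contributes $O(\Vert p_j\Vert_{\ell^\infty})$. In a component with at least two vertices, each index determines all the others up to boundedly many choices. We apply the Cauchy--Schwarz inequality to two of the factors and bound the others by their maxima. Since $\Vert p_j\Vert_{\ell^\infty}\le\Vert p_j\Vert_{\ell^2}$, the lemma follows.
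\end{proof}

We shall apply the lemma to a box $\prod_j[b_j,b_j+\ell]$ and to the set
\begin{equation}\label{eq:Z}
\mathcal Z=\{s\in[0,1]^q\ |\ (b_j+\ell s_j)_j\text{ is resonant}\}\,.
\end{equation}
The differencing argument is the following. Let $s^1,\dots,s^{3q+1}\in\mathcal Z$ be a $\delta$-free sequence, with coefficients $\lambda^k_j$. By linear dependence there are real numbers $c_k$ with
\begin{equation}\label{eq:moments}
\max_k|c_k|=1\,,\qquad\sum_kc_k\lambda_j^k(s_j^k)^e=0\quad(1\le j\le q,\ e=0,1,2)\,.
\end{equation}
By the triangle inequality,
\begin{equation}\label{eq:upper}
\Big|\sum_{j,k}c_k\lambda_j^kB(b_j+\ell s_j^k)\Big|\le(3q+1)R\,.
\end{equation}
We call \emph{$\delta$-free relation} any triple $(s,\lambda,c)$ such that $(s^k)$ is $\delta$-free of length $3q+1$, $1\le|\lambda^k_j|\le16$, and (\ref{eq:moments}) holds. These conditions are closed and do not involve $B$. A free relation has an \emph{isolated point}: if $k$ is the last index with $c_k\ne0$, then for some $j\in\mathcal G$ the point $\xi_j(s_j^k)$ differs from all the other points $\xi_{j'}(s_{j'}^{k'})$ with $c_{k'}\neq0$. From this fact and from compactness we shall obtain lower bounds which contradict (\ref{eq:upper}) for large $\ell$.

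\section{Twisted ergodic integrals: time-changes}\label{sec:tc}

In this section $S$ is an arbitrary compact hyperbolic surface.

\begin{thm}\label{thm:tc}
For almost every time-change and for every $\epsilon>0$ there is $C>0$ such that, for all $f\in W^6(M)$, $x\in M$, $\lambda\neq0$ and $\mathcal T\ge1$,
$$
\Big|\int_0^{\mathcal T}e^{i\lambda t}f(h_t^\alpha x)\,dt\Big|\le C\,\Vert f\Vert_6\,(1+|\lambda|^{-1})\,\mathcal T^{\frac12+\epsilon}\,.
$$
\end{thm}

The exponent $1/2$ cannot be lowered for any smooth time-change, the trivial one included. Indeed, by \cite{FU} a function $f\neq0$ of zero average has a non-zero spectral density. The squared $L^2$ norm of the integral, divided by $2\pi\mathcal T$, is a Fej\'er mean of that density. It therefore has a positive limit for a set of $\lambda$ of positive measure.

\subsection{Lower bounds on ergodic integrals}\label{sub:lower}

A \emph{chain} is a finite list of triples $(y_l,s_l,c_l)\in M\times[0,1]\times\R$. For $\ell\ge1$ it defines a signed measure on $M$,
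$$
\mm_\ell(f):=\ell\sum_lc_l\int_0^{s_l}f\big(y_l\,n(s)a(1/\ell)\big)\,ds\,.
$$

\begin{lemma}\label{lem:lower}
Consider a compact set of chains, with a fixed number of terms, each of which satisfies $\mm_1\neq0$. There are $c,\ell_0>0$ such that $\sum_m\mm_\ell(\psi_m)^2\ge c\,\ell$ for all these chains and all $\ell\ge\ell_0$.
\end{lemma}

\begin{proof}
We use only the eigenfunctions $e_m$ with eigenvalue $1/4+\omega_m^2$, $\omega_m\ge1$.

\emph{Step 1: asymptotic amplitudes.} For $y\in M$ and a real, compactly supported function $\chi$ of bounded variation, let
$$
v_m(u):=e^{u/2}\int\chi(s)\,e_m\big(y\,n(s)a(e^{-u})\big)\,ds\,,\qquad z_m(u):=e^{-i\omega_mu}\Big(v_m(u)-\frac{i\,v_m'(u)}{\omega_m}\Big)\,.
$$
In the coordinates $s+ie^{-u}$ on $\HH$ the Laplacian is $\partial_u^2+\partial_u+e^{-2u}\partial_s^2$. Hence
\begin{equation}\label{eq:ode}
\begin{aligned}
z_m'(u)&=-\frac{i\,e^{-i\omega_mu}}{\omega_m}\,(v_m''+\omega_m^2v_m)(u)\\
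&=\frac{i\,e^{-i\omega_mu}}{\omega_m}\,e^{-3u/2}\int\chi(s)\,\partial_s^2\big[e_m(y\,n(s)a(e^{-u}))\big]\,ds\,.
\end{aligned}
\end{equation}
Since $\partial_s$ acts as $e^uU$, one integration by parts gives $z_m'(u)=O_m(e^{-u/2}\,\mathrm{Var}\,\chi)$. Thus $z_m(u)$ has a limit $\beta_m(y,\chi)$ as $u\to+\infty$, which is bounded in $y$. A change of variables gives
\begin{equation}\label{eq:scale}
\big|\beta_m\big(y,\chi((\cdot-b)/\delta)\big)\big|=\delta^{1/2}\,\big|\beta_m(y\,n(b)a(\delta),\chi)\big|\,.
\end{equation}
We extend $v_m$, $z_m$, $\beta_m$ to chains by linearity, with $\chi=1_{[0,s_l]}$. The convergence is uniform on compact sets of chains, so $\beta_m$ depends continuously on the chain.

For $u=\log\ell$ we have $\mm_\ell(e_m)=\ell^{1/2}v_m(u)$ and $\mm_\ell(Xe_m)=\ell^{1/2}(v_m/2-v_m')(u)$. Hence
$$
\mm_\ell(e_m)^2+\mm_\ell(Xe_m)^2\gtrsim\ell\,|z_m(\log\ell)|^2\,.
$$
Suppose we know that every chain with $\mm_1\ne0$ has some $\beta_m\ne0$. By compactness, a fixed finite sum $\sum|\beta_m|^2$ is then bounded below on our set. The lemma follows, because $e_m$ and $Xe_m$ are finite linear combinations of the functions $\psi_{m'}$. It remains to prove the non-vanishing.

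\emph{Step 2: comparison with the initial data.} For a sequence $b=(b_m)$ and $\Omega\ge1$, let $|b|_\Omega^2:=\Omega^{-1}\sum_{1\le\omega_m\le\Omega}|b_m|^2$. We claim that for every chain
\begin{equation}\label{eq:close}
\lim_{\Omega\to\infty}|\beta-z(0)|_\Omega=0\,.
\end{equation}
We use the trace inequality for functions $e$ on $S$,
\begin{equation}\label{eq:trace}
\int_{-2}^2|e(h_sy)|^2\,ds\lesssim\Vert e\Vert_{L^2(S)}\Vert e\Vert_{H^1(S)}\,,
\end{equation}
which is uniform in $y$. Apply it to $\sum b_me_m$ and to $|\nabla\sum b_me_m/\omega_m|$, with sums over $1\le\omega_m\le\Omega$. By duality, for $\chi$ supported in $[-2,2]$,
\begin{equation}\label{eq:z0}
|z(0)|_\Omega\lesssim\Vert\chi\Vert_{L^2}\,.
\end{equation}
The embedding $H^{5/4}(S)\subset C^0(S)$ gives $\sum_{1\le\omega_m\le\Omega}e_m^2/\omega_m^2\lesssim\Omega^{1/2}$ everywhere on $S$. If $\chi$ is smooth, we integrate by parts twice in (\ref{eq:ode}) and use Minkowski's inequality to get
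\begin{equation}\label{eq:smooth}
|\beta-z(0)|_\Omega\lesssim\Omega^{-1/4}\Vert\chi''\Vert_{L^1}\,.
\end{equation}
In particular, for a fixed smooth $\chi$ supported in $[-2,2]$, $|\beta(y,\chi)|_\Omega$ is bounded uniformly in $y$ and $\Omega$.

Now let $\chi=1_{[0,s_0]}$ with $s_0\in[0,1]$. Fix a smooth function $\vartheta$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$, and let $\chi_n(s):=\vartheta(2^ns)-\vartheta(2^n(s-s_0))$. By (\ref{eq:scale}), applied to $1_{[0,\infty)}-\vartheta$, we have $\beta_m(y,\chi_n)\to\beta_m(y,\chi)$ for each $m$. By (\ref{eq:scale}), applied to the smooth function $\vartheta(2\,\cdot)-\vartheta$, we have $|\beta(y,\chi_{n+1}-\chi_n)|_\Omega\lesssim2^{-n/2}$. Thus $|\beta(y,\chi-\chi_n)|_\Omega\lesssim2^{-n/2}$, uniformly in $\Omega$. By (\ref{eq:z0}) the same bound holds for the initial data $z(0)$ of $\chi-\chi_n$. Together with (\ref{eq:smooth}) for $\chi_n$, this proves (\ref{eq:close}).

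\emph{Step 3: the initial data are large.} This is a weak form of the Kuznecov formula \cite{Ze}. Let $\mm_1\neq0$. Distinct horocycles of $\HH$ meet in at most two points. Hence there is a small disc in $S$ on which the projection of $\mm_1$ is a non-zero multiple of the length on a single horocyclic arc. For large $\Omega_0$, a bump function $e$ of width $1/\Omega_0$ around a piece of that arc satisfies
$$
\mm_1(e)=1\,,\qquad\Vert e\Vert^2_{L^2(S)}\lesssim1/\Omega_0\,,\qquad\Vert e\Vert^2_{H^1(S)}\lesssim\Omega_0\,.
$$
By (\ref{eq:trace}), the eigenfunctions with $\omega_m>\Omega$ contribute $O((\Omega_0/\Omega)^{1/2})$ to $\mm_1(e)$. The finitely many eigenfunctions that we discarded contribute $O(\Omega_0^{-1/2})$. Fix a large value of the ratio $\Omega/\Omega_0$. Since $\mm_1(e_m)=\operatorname{Re}z_m(0)$, for all large $\Omega_0$ we get
$$
1/2\le\Vert e\Vert_{L^2(S)}\,\Omega^{1/2}\,|z(0)|_\Omega\lesssim|z(0)|_\Omega\,.
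$$
By (\ref{eq:close}), the sequence $\beta$ is not zero.
\end{proof}

\begin{lemma}\label{lem:counttc}
For $x\in M$ let $B(t):=\big(\int_0^t\psi_m(h_ux)\,du\big)_m\in\ell^2$. Then (\ref{eq:count}) holds for all $\ell\ge R^2$, with a constant independent of $x$, $R$ and $\ell$.
\end{lemma}

\begin{proof}
Since $M$ is compact and there are no periodic orbits, the arcs $s\mapsto h_sy$, $s\in[0,1]$, are $K$-bi-Lipschitz for some $K$ independent of $y$. Fix an integer $\Lambda\ge\max\{2,C(q,K)\}$, and let $\mathcal G=\{1,\dots,q\}$.

To $y\in M^q$ and to a $(1/\Lambda)$-free relation for the arcs $\xi_j(s)=h_sy_j$, we attach the chain $(y_j,s_j^k,c_k\lambda_j^k)_{j,k}$. These chains form a compact set. By (\ref{eq:moments}),
$$
\mm_1(Uf)=\sum_{j,k}c_k\lambda_j^k\,f(\xi_j(s_j^k))\,,
$$
so the isolated point shows that $\mm_1\neq0$.

Given a box $\prod_j[b_j,b_j+\ell']$, take $y_j=x\,n(b_j)a(\ell')$. By (\ref{eq:moments}) again, the vector in (\ref{eq:upper}) is $(\mm_{\ell'}(\psi_m))_m$. Lemma~\ref{lem:lower} therefore contradicts (\ref{eq:upper}) as soon as $\ell'\ge C_1R^2$, for a suitable integer $C_1$. So for such boxes the set (\ref{eq:Z}) satisfies (\ref{eq:pair}), with constant $\Lambda$.

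For a union $J$ of intervals $I$, put $\Vert p\Vert_J:=(\sum_{I\subset J}p_I^2)^{1/2}$, where $p$ is extended by zero. Consider nested partitions of $\R$ into such unions, of lengths $C_1\Lambda^n\ell$ with $n\ge0$. The part of the sum (\ref{eq:count}) inside a box $\prod_jJ_j$ of level $n$ is at most $C_1^{q/2}\Lambda^n\prod_j\Vert p\Vert_{J_j}$. This is the Cauchy--Schwarz inequality for $n=0$, and the inductive step is (\ref{eq:pair}). We conclude by taking the first $n$ with $\Lambda^n\ge N$.
\end{proof}

\subsection{Large deviations}

Let $w$ be a $(T,L)$-weight and $J\subset[-T,T]$ an interval. Put
$$
Y(J):=\int_JF(h_tx)\,w(\tau(x,t))\,dt\,.
$$
Let $\ell_L:=\max\{1,L^2\}$, and let $I$ run over the intervals cut out by $\ell_L\Z$. For $A\ge1$ define
$$
Q_A(w,J):=1+\sup\Big(\sum_I|Y(I\cap J')|^2\Big)^{1/2}.
$$
The supremum is over intervals $J'\subset J$, points $x$, zero-average functions $F$ with $\Vert F\Vert_4\le1$, and continuous functions $\alpha$ with $1/A\le\alpha\le A$.

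\begin{lemma}\label{lem:ld}
Fix $A\ge1$ and $\epsilon>0$. Let $\alpha=\alpha_0+s\varphi$ with $s\in[1/A,A]$, and let $F$ have zero average and $\Vert F\Vert_4\le1$. The probability that
$$
1/A\le\alpha\le A\qquad\text{and}\qquad|Y(J)|>T^\epsilon Q_{3A}(w,J)
$$
decays faster than any power of $T$, uniformly in $s$, $F$, $x$, $w$ and $J$.
\end{lemma}

\begin{proof}
Let $\eta=\epsilon/3$ and $\delta=T^{-\eta}$. Write $\varphi=\sqrt{1-\delta^2}\,\varphi'+\delta\varphi''$, with independent copies $\varphi'$ and $\varphi''$, so that $\alpha=\alpha'+s\delta\varphi''$. The event $\mathcal E=\{\Vert s\delta\varphi''\Vert_\infty\le1/(3A)\}$ fails with probability smaller than any power of $T$. We may therefore condition on a value of $\alpha'$ with $2/(3A)\le\alpha'\le2A$. Then $1/(3A)\le\alpha\le3A$ on $\mathcal E$. Let $\E$ denote the expectation over $\varphi''$.

Let $\ell=\lceil T^{4\eta}\rceil\ell_L$ and $R=\ell^{1/2}$. We apply (\ref{eq:square}) to the variables $Y_I=Y(I\cap J)$, where $I$ now runs over the $O(T)$ intervals cut out by $\ell\Z$ which meet $J$. If $t$ is not resonant and $1\le|L\lambda_j|\le16$, then
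$$
\Big|\E\,e^{i\sum_j\lambda_j\tau(x,t_j)}\Big|=\exp\Big(-\frac{s^2\delta^2}{2}\Big|\sum_j\lambda_jB(t_j)\Big|^2\Big)\le\exp\Big(-\frac{T^{2\eta}}{2A^2}\Big)\,.
$$
Thus the non-resonant boxes contribute $O(1)$. On $\mathcal E$ the Cauchy--Schwarz inequality gives $\sum_I|Y_I|^2\lesssim T^{4\eta}Q_{3A}(w,J)^2$, and in any case this sum is $O(T^4)$. Hence
$$
\E|Y(J)|^q\lesssim T^{2+2\eta q}\,Q_{3A}(w,J)^q\,.
$$
By Markov's inequality the conditional probability is $O(T^{2-\eta q})$, and $q$ is arbitrary.
\end{proof}

\begin{lemma}\label{lem:uniform}
Fix a family of weights. For almost every time-change there is $A\ge1$ such that, for every $\epsilon>0$,
$$
|Y(J)|\lesssim T^\epsilon\,Q_A(w,J)\,\Vert F\Vert_6\,,
$$
uniformly in $T$, $w\in\mathcal W_T$, $J\subset[-T,T]$, $x\in M$ and $F\in W^6(M)$ of zero average.
\end{lemma}

\begin{proof}
Let $\{F_m\}_{m\geq1}$ be an orthogonal basis of non-constant Laplace eigenfunctions of $M$, ordered by eigenvalue and normalized by $\Vert F_m\Vert_4=1$. They are bounded in $C^1$. By Weyl's law and the Cauchy--Schwarz inequality, $F=\sum b_mF_m$ with
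$$
\sum_{m\ge m_0}|b_m|\lesssim m_0^{-1/6}\Vert F\Vert_6\,.
$$
The terms with $m>T^{12}$ thus contribute $O(\Vert F\Vert_6)$, and it suffices to treat $F=F_m$ with $m\le T^{12}$. We can shrink $J$ so that its endpoints lie in $T^{-1}\Z$, at the cost of $O(1)$.

Fix an integer $A$ and a rational $\epsilon>0$. Let $x$ and $s$ run over $T^{-8}$-nets of $M$ and of $\{1/A\le|s|\le A\}\subset\R^d$. The number of choices of $(w,J,m,x,s)$ is polynomial in $T$, and $\alpha_s$ has the law of $\alpha_0+|s|\varphi$. By the Borel--Cantelli lemma, almost surely the event of Lemma~\ref{lem:ld} occurs for none of these choices once $T$ is large. This holds for all $A$ and $\epsilon$ simultaneously.

Given $s\ne0$ with $\alpha_s>0$, choose $A$ such that $1/A\le|s|\le A$ and $2/A\le\alpha_s\le A/2$. For large $T$ the nearest point $s'$ of the net satisfies $1/A\le\alpha_{s'}\le A$. Since $\Vert Dh_t\Vert\lesssim1+t^2$ and $|w'|\le16T^2$, the integral $Y(J)$ is $O(T^6)$-Lipschitz in $(x,s)$. The bound on the net therefore gives the statement, with $3A$ in place of $A$. Finitely many values of $T$ are absorbed by the constant.
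\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tc}]
We can assume that $\mathcal T$ is large. A constant function contributes $O(1/|\lambda|)$, so we can also assume that $F=\alpha f$ has zero average. The bound is trivial for $|\lambda|\le1/\mathcal T$, and for $|\lambda|\ge\mathcal T$ it follows by integration by parts.

For the remaining range, let $\mathcal W_T$ consist of the functions $e^{i\lambda u}$ with $\lambda\in T^{-1/2}\Z$ and $0<|\lambda|\le T^{1/2}/2$, each with $L=1/|\lambda|$. Take $T=\lceil\mathcal T\rceil^6$. We can replace $\lambda$ by the nearest such frequency, at the cost of $O(\Vert f\Vert_\infty)$. By (\ref{eq:change}) the integral is then $Y(J)$, for an interval $J\subset[0,T]$ of length $O(\mathcal T)$. Trivially
$$
Q_A(w,J)\lesssim(\ell_L\mathcal T)^{1/2}\le(1+|\lambda|^{-1})\,\mathcal T^{1/2}\,,
$$
and Lemma~\ref{lem:uniform} concludes the proof.
\end{proof}

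\section{Twisted ergodic integrals: the classical flow}\label{sec:cl}

We now keep $\alpha=1$ and vary the hyperbolic metric.

\begin{thm}\label{thm:cl}
Let $\epsilon>0$, and fix a family of weights, all with $L=1$. There is $r=r(\epsilon)$ such that, for typical surfaces, there is $C>0$ for which
$$
\Big|\int_Jf(h_tx)\,w(t)\,dt\Big|\le C\,\Vert f\Vert_{C^r}\,T^\epsilon\big(1+\Vert w\Vert_{L^2[-T,T]}\big)
$$
for all $f\in C^r(M)$, $x\in M$, $T\ge2$, $w\in\mathcal W_T$ and all intervals $J\subset[-T,T]$. In particular, for typical surfaces and for all $\lambda\ne0$, $x\in M$ and $\mathcal T\ge1$,
$$
\Big|\int_0^{\mathcal T}e^{i\lambda t}f(h_tx)\,dt\Big|\le C_\lambda\,\Vert f\Vert_{C^r}\,\mathcal T^{\frac12+\epsilon}\,.
$$
\end{thm}

The second statement follows from the first one for $\mathcal W_T=\{e^{it},e^{-it}\}$, because conjugation by $a(|\lambda|)$ reduces any frequency $\lambda\ne0$ to $\pm1$.

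\subsection{Poincar\'e series}

The group $G$ acts continuously and isometrically on the space of integrable measurable quadratic differentials $\Phi$ on $\HH$, with the $L^1$ norm $\Vert\Phi\Vert$. The Poincar\'e series $\Theta\Phi=\sum_{\gamma\in\Gamma}\gamma^*\Phi$ is a differential on $S$. Its $L^1$ norm on $S$ satisfies $\Vert\Theta\Phi\Vert\le\Vert\Phi\Vert$, with equality if $\Phi$ is carried by a set which injects into $S$.

In this subsection we assume that, for some $c_*>0$ and for all finite real combinations,
\begin{equation}\label{eq:star}
\Big|\sum_lc_lB(t_l)\Big|\ge c_*\Big\Vert\Theta\Big(\sum_l\frac{c_l\,dz^2}{z-t_l}\Big)\Big\Vert\qquad\text{whenever }\sum_lc_l=\sum_lc_lt_l=0\,.
\end{equation}
For $J=[b,b+\ell]$ put $g_J:=n(b)a(\ell)$ and $z_J:=g_J(i)=b+i\ell$.

\begin{lemma}\label{lem:onescale}
There are $\rho_1=\rho_1(q)$, a power of two $\Lambda_*=\Lambda_*(q)$, and $C_1=C_1(q,c_*)$ with the following property. Call $J$ \emph{thin} if the injectivity radius of $S$ at $z_J$ is at most $\rho_1$, and \emph{thick} otherwise. Let $\prod_jJ_j$ be a box of side $\ell\ge C_1R$. Then there is a power of two $\Lambda\in[2,\Lambda_*]$ such that, for the division of the box into $\Lambda^q$ equal boxes and for all $p_j\ge0$,
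$$
\sum_{m\text{ resonant}}\ \prod_jp_j(m_j)\le\Lambda\prod_{J_j\text{ thick}}\Vert p_j\Vert_{\ell^2}\prod_{J_j\text{ thin}}\Vert p_j\Vert_{\ell^1}\,.
$$
\end{lemma}

\begin{proof}
\emph{Step 1: a compact family.} Let $D\ge0$. Consider elements $\xi_1,\dots,\xi_q\in G$ which move the point $i$ by at most $qD$. They define $K$-bi-Lipschitz maps from $[0,1]$ to the circle $\partial\HH$ with its spherical metric, where $K=K(q,D)$. Fix a power of two $\Lambda(D)\ge\max\{2,C(q,K)\}$.

Consider also a partition of $\{1,\dots,q\}$ into \emph{clusters} $\mathcal C$, a union $\mathcal G$ of clusters, and a $(1/\Lambda(D))$-free relation. Put
$$
\Phi_j:=\sum_k\frac{c_k\lambda_j^k\,dz^2}{z-s_j^k}\,,\qquad\Phi_{\mathcal C}:=\sum_{j\in\mathcal C}(\xi_j)_*\Phi_j\,.
$$
By (\ref{eq:moments}) we have $\Phi_j=O(|z|^{-4})\,dz^2$ at infinity, uniformly. Thus $\Phi_j$ is regular at $\infty$, and it depends continuously in $L^1$ on the data. The isolated point is a pole of $\Phi_{\mathcal C}$ for some cluster $\mathcal C\subset\mathcal G$, so this rational differential is not zero.

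The data range over a compact set. Hence there are $c_0(D)>0$ and $\Delta(D)>D$ such that, for all data:
\begin{itemize}
\item $\Vert\Phi_{\mathcal C}\Vert\ge3c_0(D)$ for some cluster $\mathcal C\subset\mathcal G$;
\item the total mass of all the $\Phi_{\mathcal C}$ outside the hyperbolic disc of centre $i$ and radius $\Delta(D)/2$ is at most $c_0(D)$.
\end{itemize}

\emph{Step 2: choice of the clusters.} Let $D_0=0$ and $D_{n+1}=\Delta(D_n)$. Put $\rho_1:=D_{q^2+1}$ and $\Lambda_*:=\max_{n\le q^2}\Lambda(D_n)$. Given the box, there is $n\le q^2$ such that none of the mutual distances in $S$ of the points $z_{J_j}$ lies in $(D_n,D_{n+1}]$. Let $D=D_n$ and $\Lambda=\Lambda(D)$.

Join two indices if their points are within $D$ of each other in $S$, and let the clusters be the connected components. In each cluster choose an index $j$, with $J_j$ thick if possible, and put $g_{\mathcal C}:=g_{J_j}$. Let $\mathcal G$ be the union of the clusters which contain a thick interval. For $j\in\mathcal C$ we have $g_{J_j}\in\Gamma g_{\mathcal C}\,\xi_j$, with $\xi_j$ as in Step 1.

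\emph{Step 3: there is no free sequence.} Suppose that the set (\ref{eq:Z}) contains a $(1/\Lambda)$-free sequence of length $3q+1$. For the resulting relation,
$$
\Theta\Big(\sum_{j,k}\frac{c_k\lambda_j^k\,dz^2}{z-b_j-\ell s_j^k}\Big)=\ell\sum_j\Theta\big((g_{J_j})_*\Phi_j\big)=\ell\sum_{\mathcal C}\Theta\big((g_{\mathcal C})_*\Phi_{\mathcal C}\big)\,.
$$
Split each $\Phi_{\mathcal C}$ into its parts inside and outside the disc of Step 1. The inner parts have disjoint supports in $S$, since distinct clusters are more than $\Delta(D)$ apart. For $\mathcal C\subset\mathcal G$ the disc injects into $S$, so the Poincar\'e series of one of the inner parts has norm at least $2c_0(D)$. The outer parts contribute at most $c_0(D)$. Thus the displayed differential has norm at least $c_0(D)\,\ell$.

By (\ref{eq:star}), this contradicts (\ref{eq:upper}) if $C_1$ is large enough. Lemma~\ref{lem:pair} now gives the statement.
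\end{proof}

\begin{lemma}\label{lem:countcl}
For all $q$ and $\rho_0>0$ there is $\rho=\rho(q,\rho_0)$ such that, if $S$ is $(\rho_0,\rho)$-tame, then (\ref{eq:count}) holds for all $\ell\ge R/2$. The constant depends only on $q$, $\rho_0$ and $c_*$.
\end{lemma}

\begin{proof}
Let $h$ be a large integer, to be chosen, and let $\rho:=2\rho_1+4h$. Bisect an interval $J$ repeatedly, $h$ times. We call the intervals so obtained, $J$ included, its \emph{descendants}, and the smallest ones its \emph{leaves}.

We first count the thin descendants. For a thin descendant $J'$ there is $\gamma\ne1$ in $\Gamma$ which moves $z_{J'}$ by at most $2\rho_1$. Since $\mathrm{dist}(z_J,z_{J'})\le2h$, it moves $z_J$ by at most $\rho$. By tameness all these elements have the same axis. Their translation lengths exceed $\rho_0$, so the points $z_{J'}$ lie within a distance $c(\rho_0,\rho_1)$ of that axis. Such a neighbourhood of a geodesic meets any horocycle in at most two arcs of bounded length. The points $z_{J'}$ of one generation are equally spaced, at distance $1$, along a horocycle. Hence there are at most $C_2h$ thin descendants, with $C_2=C_2(q,\rho_0)$.

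Now consider a box $\prod_jJ_j$ whose leaves have length at least $C_1R$, and functions $p_j\ge0$ on the leaves of $J_j$. We claim that, for a suitable $h=h(q,\rho_0)$,
\begin{equation}\label{eq:macro}
\sum_{\text{resonant boxes of leaves}}\ \prod_jp_j(I_j)\le4^h\prod_j\Vert p_j\Vert_{\ell^2}\,.
\end{equation}
Consider the descendants of $J_j$ which lie at most $\log_2\Lambda_*$ generations below a thin one. Declare two leaves equivalent if they lie in the same members of this family. Dyadic intervals are nested, so there are at most $2\Lambda_*C_2h+1$ classes.

Assume first that each $p_j$ is supported on one class. If a thin descendant is divided into $\Lambda\le\Lambda_*$ equal descendants, then at most one of them meets the support. So the $\ell^1$ norms in Lemma~\ref{lem:onescale} are equal to the $\ell^2$ norms. It follows by induction that the part of the sum inside a box $\prod_jJ_j'$ lying $n$ generations above the leaves is at most
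$$
\Lambda_*^{q/2}\,2^n\prod_j\Vert p_j1_{J_j'}\Vert_{\ell^2}\,.
$$
Indeed, for $2^n\le\Lambda_*$ this is the Cauchy--Schwarz inequality, and otherwise Lemma~\ref{lem:onescale} reduces $n$ by $\log_2\Lambda$ at the cost of a factor $\Lambda$. Summing over the classes, we get the constant $(2\Lambda_*C_2h+1)^q\Lambda_*^{q/2}2^h$. This is at most $4^h$ for large $h$, which proves (\ref{eq:macro}).

Finally, group the given intervals into intervals of length $\lceil2C_1\rceil\ell$ by the Cauchy--Schwarz inequality, and apply (\ref{eq:macro}) $\lceil(\log_2N)/h\rceil$ times. The total constant is $O(4^hN^2)$.
\end{proof}

\subsection{Deformations as time-changes}

We use the following standard facts (see \cite{AB} and \cite[Chapters 4 and 6]{Hu}).
\begin{enumerate}
\item[(a)] For $\mu\in L^\infty(\C)$ of norm less than $1$, there is a unique quasiconformal homeomorphism of the sphere with Beltrami coefficient $\mu$ which fixes $0,1,\infty$. Its value at a point $t$ is holomorphic in $\mu$. The derivative of this value at $0$, in the direction $\mu$, is
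$$
-\frac1\pi\int_\C\mu(z)\Big(\frac1{z-t}-\frac t{z-1}+\frac{t-1}z\Big)\,dx\,dy\,.
$$
\item[(b)] The $K$-quasiconformal homeomorphisms which fix $0,1,\infty$ are uniformly $(1/K)$-H\"older in the spherical metric.
\item[(c)] The $\Gamma$-invariant coefficients on $\HH$, extended to $\C$ by reflection, project onto Teichm\"uller space by an analytic submersion. Two of them have the same image if and only if their homeomorphisms agree on $\R$. The quotient of the $L^\infty$ norm is a continuous norm on the tangent bundle.
\end{enumerate}

Fix a $(\rho_0,\rho)$-tame surface $\Gamma_0\backslash\HH$ of genus $\mathbf g$, with $\rho=\rho(q,\rho_0)$. Constants may now depend on this surface. Choose invariant coefficients $\mu^1,\dots,\mu^{6\mathbf g-6}$, extended by reflection, which project to a real basis of the tangent space. For $\theta$ in a small ball $\mathbb B\subset\C^{6\mathbf g-6}$ around $0$, let $\zeta_\theta$ be the normalized homeomorphism with coefficient $\sum_l\theta_l\mu^l$. We take $\mathbb B$ so small that these maps are $2$-quasiconformal, and that the Fuchsian groups
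$$
\Gamma_\theta:=\zeta_\theta\,\Gamma_0\,\zeta_\theta^{-1}\,,\qquad\theta\in\overline{\mathbb B}\text{ real}\,,
$$
lie in a chart of Teichm\"uller space, with coordinate $\theta$, which consists of $(\rho_0,\rho)$-tame surfaces. Below, $O\Subset O'$ are real balls around $0$, relatively compact in $\mathbb B$.

For a positively oriented triple $\bb$ of distinct points of $\partial\HH$, let $g_{\theta,\bb}$ be the M\"obius map which sends $(0,1,\infty)$ to $\zeta_\theta(\bb)$. Fix a compact set $\mathcal F$ of triples which meets every $\Gamma_0$-orbit. By (a) and (b), for $\bb\in\mathcal F$ the map $g_{\theta,\bb}$ stays in a compact subset of $PSL(2,\C)$. It is holomorphic in $\theta$ and uniformly $\frac12$-H\"older in $\bb$. For real $\theta$, the point $\Gamma_\theta\,g_{\theta,\bb}$ depends only on the $\Gamma_0$-orbit of $\bb$, and every point of $\Gamma_\theta\backslash G$ has this form.

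Let $\bb\in\mathcal F$, $\theta_0\in O$ and $J'=[t_0,t_1]$. Define
\begin{equation}\label{eq:tau}
x_\theta:=g_{\theta,\bb}\,g_{J'}^{-1}\,,\qquad\tau_\theta:=x_\theta^{-1}\circ\zeta_\theta\circ\zeta_{\theta_0}^{-1}\circ x_{\theta_0}\,,\qquad B(t):=\nabla_\theta\,\tau_\theta(t)\big|_{\theta=\theta_0}\,.
\end{equation}
The map $\tau_\theta$ is $4$-quasiconformal and fixes $t_0,t_1,\infty$. It is holomorphic in $\theta$, and it is the identity for $\theta=\theta_0$. For real $\theta$ it restricts to an increasing homeomorphism of $J'$, which plays the role of the time-change.

\begin{lemma}\label{lem:deform}
The curve $B$ satisfies (\ref{eq:star}) for the group $\Gamma=x_{\theta_0}^{-1}\Gamma_{\theta_0}x_{\theta_0}$, with $c_*$ independent of $\bb$, $\theta_0$ and $J'$.

Moreover, fix $\eta>0$ and let $T$ be large. Let $\max\{|J'|,T^{3\eta}\}\le H\le2T$ and $\delta=H^{-1/2}$. For $\theta=\theta_0+\delta v$ with $v$ complex and $|v|<2$, and for $u,u'\in J'$,
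\begin{equation}\label{eq:local}
\tau_\theta(u)=u+\delta\,v\cdot B(u)+O(1)\,,\qquad\Big|\frac{\tau_\theta(u)-\tau_\theta(u')}{u-u'}-1\Big|\le\frac1{10}\ \text{ if }|u-u'|\ge\frac12\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi=\sum_lc_l\,dz^2/(z-t_l)$ be as in (\ref{eq:star}), with $\Theta\Phi\neq0$. Let $\mu=\overline{\Theta\Phi}/|\Theta\Phi|$, extended by reflection. For small real $s$, consider the homeomorphism with coefficient $s\mu$ which fixes $t_0,t_1,\infty$. By (c), it agrees on $\R$ with $\tau_{\theta(s)}$, for a smooth real path with $\theta(0)=\theta_0$ and $|\theta'(0)|\lesssim1$. In the formula of (a), the terms other than $1/(z-t)$ are affine in $t$, for this normalization as well. They cancel in the sum over $l$, and by unfolding
$$
\theta'(0)\cdot\sum_lc_lB(t_l)=-\frac2\pi\operatorname{Re}\int_\HH\mu\,\Phi=-\frac2\pi\Vert\Theta\Phi\Vert\,.
$$
This proves (\ref{eq:star}).

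Rescale $J'$ to $[0,1]$ and apply (b) to $\tau_\theta$ and to its inverse. We find that, on all of $\mathbb B$, $\tau_\theta(u)-u=O(H)$ and the modulus of the difference quotient in (\ref{eq:local}) lies between $T^{-C}$ and $T^C$. The first formula follows from Cauchy's estimates, since $H\delta^2=1$. The logarithm of the difference quotient is holomorphic on $\mathbb B$, vanishes at $\theta_0$, and has real part $O(\log T)$. By the Borel--Carath\'eodory inequality it is $O(\delta\log T)$ for $|v|<2$, and $\delta\log T\to0$.
\end{proof}

\subsection{Moments over Teichm\"uller space}

Let $\Psi\in C^\infty(G)$ be supported in a fixed compact set. For real $\theta$ let
$$
f_\theta(g):=\sum_{\gamma\in\Gamma_\theta}\Psi(\gamma g)\,.
$$
The sum is locally finite, uniformly in $\theta\in O'$. Hence, for $g$ in a compact set, the $C^k$ norm of $(\theta,g)\mapsto f_\theta(g)$ is $O(\Vert\Psi\Vert_{C^k})$. For a $(T,1)$-weight $w$ and an interval $J\subset[-T,T]$, put
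$$
Y^*_J(\theta):=\sup_{x\in G}\ \sup_{J'\subset J}\Big|\int_{J'}f_\theta(x\,n(t))\,w(t)\,dt\Big|\,,
$$
where $J'$ runs over intervals.

\begin{lemma}\label{lem:step}
Let $0<\eta<1/3$ and $r_0=\lceil3q/\eta\rceil$. Let $H=|J|\ge T^{3\eta}$ and $R=H^{1/2}T^\eta$. Let $\mathcal P$ be a partition of $J$ into equal intervals of length between $R/2$ and $R$. Then
$$
\Vert Y^*_J\Vert_{L^q(O)}\lesssim T^{32/q}\Big[\Big(\sum_{I\in\mathcal P}\Vert Y^*_I\Vert^2_{L^q(O')}\Big)^{1/2}+T^{-1}\Vert\Psi\Vert_{C^{r_0}}\Big]\,.
$$
\end{lemma}

\begin{proof}
We can assume that $T$ is large and that $\Vert\Psi\Vert_{C^{r_0}}=1$. Put $\Sigma(\theta):=\sum_{I\in\mathcal P}Y_I^*(\theta)^2$.

\emph{Step 1: removal of the supremum.} At the cost of $O(T^{-1})$, we can take the endpoints of $J'$ in $T^{-2}\Z$, which leaves $O(T^6)$ choices. If $|J'|\le R$, then $J'$ is covered by $O(1)$ intervals of $\mathcal P$, and the integral is $O(\Sigma^{1/2})$. So let $|J'|>R$. The supremum over $x$ is the supremum over $\bb\in\mathcal F$ of the modulus of
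$$
Y(\theta):=\int_{J'}f_\theta(x_\theta\,n(t))\,w(t)\,dt\,,
$$
with $x_\theta$ as in (\ref{eq:tau}). For $t\in J'$ we have $g_{J'}^{-1}n(t)=n(s)a(1/|J'|)$ with $s\in[0,1]$, and right multiplication by this element is $O(T)$-Lipschitz. Thus $Y$ is $\frac12$-H\"older in $\bb$, with constant $O(T^3)$. At the cost of $O(T^{-1})$, we can take $\bb$ in a $T^{-8}$-net of $\mathcal F$.

There are $O(T^{30})$ pairs $(J',\bb)$ in all. By Minkowski's inequality it suffices to prove, for each of them, that
\begin{equation}\label{eq:goal}
\int_O|Y|^q\,d\theta\lesssim T^2\int_{O'}\Sigma^{q/2}\,d\theta+T^{-q}\,.
\end{equation}

\emph{Step 2: local form of the integral.} Fix $\theta_0\in O$. Let $\theta=\theta_0+\delta v$, with $\delta=H^{-1/2}$, $v$ real and $|v|\le1$. Divide $J'$ by points $u_m$ into equal intervals of length between $1/2$ and $1$. Then $Y=\sum_mX_m$, where $X_m$ is the integral over $[\tau_\theta(u_m),\tau_\theta(u_{m+1})]$. Let $y=y_m(\theta)$ be the length of this interval.

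The map $x_\theta\,n(\tau_\theta(u_m))\,a(y)$ sends $(0,1,\infty)$ to the image under $\zeta_\theta$ of the triple $\zeta_{\theta_0}^{-1}x_{\theta_0}(u_m,u_{m+1},\infty)$. This triple does not depend on $\theta$. Let $\bb_m\in\mathcal F$ be a point of its $\Gamma_0$-orbit. Then
$$
X_m=\int e^{i\lambda\tau_\theta(u_m)}\;y\int_0^1f_\theta\big(g_{\theta,\bb_m}\,n(s)a(1/y)\big)\,e^{i\lambda ys}\,ds\;d\sigma(\lambda)\,.
$$
By (\ref{eq:local}) and Cauchy's estimates, the real functions $y$, $1/y$ and $\tau_\theta(u_m)-u_m-\delta\,v\cdot B(u_m)$ have bounded derivatives of every order in $v$. Therefore
$$
X_m=\int e^{i\lambda\delta\,v\cdot B(u_m)}A_m(v,\lambda)\,d\sigma(\lambda)\,,\qquad\Vert A_m(\cdot,\lambda)\Vert_{C^{r_0}}\lesssim1\,.
$$

\emph{Step 3: the square function.} Let $\E$ denote integration in $v$ against a fixed smooth probability density, supported in the unit ball and positive on $\{|v|\le1/2\}$. Suppose that $(u_{m_1},\dots,u_{m_q})$ is not resonant. Then the linear phases in the product $X_{m_1}\overline{X_{m_2}}\cdots$ have gradients larger than $\delta R=T^\eta$. Integrating by parts $r_0$ times, we get
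$$
\big|\E\,X_{m_1}\overline{X_{m_2}}\cdots\overline{X_{m_q}}\big|\lesssim T^q\,T^{-\eta r_0}\le T^{-2q}\,.
$$
There are $O(T^q)$ such tuples.

Group the terms $X_m$ into sums $Y_I$ of $\lceil R\rceil$ consecutive terms; the last sum may be shorter. The corresponding intervals $I$ have length $\ell\in[R/2,2R]$. By Lemmas~\ref{lem:countcl} and~\ref{lem:deform} we can apply (\ref{eq:square}), which gives
$$
\E|Y|^q\lesssim T^2\,\E\Big(\sum_I|Y_I|^2\Big)^{q/2}+T^{-q}\,.
$$
The sum $Y_I$ is the integral over $\tau_\theta(I\cap J')$. By (\ref{eq:local}), each of these intervals meets $O(1)$ members of $\mathcal P$, and conversely. Hence $\sum_I|Y_I|^2\lesssim\Sigma(\theta)$. We obtain (\ref{eq:goal}) by summing over a maximal $(\delta/2)$-separated set of points $\theta_0\in O$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cl}]
Assume that $\epsilon<1$, and let $\eta=\epsilon/4$. Choose $n$ with $2^{1-n}\le\eta$, and an even integer $q\ge32n/\eta$. Given $\rho_0$, take $\rho=\rho(q,\rho_0)$ from Lemma~\ref{lem:countcl}. None of these choices depends on the genus. Countably many charts $O$ cover the tame surfaces, so it suffices to treat one of them.

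We apply Lemma~\ref{lem:step} to $[-T,T]$, then to the intervals of the partition, and so on, each time on a slightly larger ball. Each step replaces $H/T^{2\eta}$ by at most its square root. After at most $n$ steps the intervals have length at most $T^{3\eta}$. For such an interval the Cauchy--Schwarz inequality gives
$$
Y^*_I\lesssim T^{3\eta/2}\,\Vert w\Vert_{L^2(I)}\,\Vert\Psi\Vert_{C^0}\,.
$$
Each generation has $O(T)$ intervals, so the error terms are square-summable with a bounded sum. Since $32n/q\le\eta$, we obtain
$$
\Vert Y^*_{[-T,T]}\Vert_{L^q(O)}\lesssim T^{5\eta/2}\big(1+\Vert w\Vert_{L^2[-T,T]}\big)\Vert\Psi\Vert_{C^{r_0}}\,.
$$
Let
$$
C_\Psi(\theta):=\sup_{T\ge2}\ \sup_{w\in\mathcal W_T}\frac{Y^*_{[-T,T]}(\theta)}{T^\epsilon\,(1+\Vert w\Vert_{L^2[-T,T]})}\,.
$$
Since $\sum_TT^{1-3\eta q/2}<\infty$, we have $\Vert C_\Psi\Vert_{L^q(O)}\lesssim\Vert\Psi\Vert_{C^{r_0}}$.

It remains to treat all functions at once. Let $r=r_0+4$. Fix $\chi\ge0$ in $C_c^\infty(G)$, positive at all the points $g_{\theta,\bb}$ with $\theta\in O$ and $\bb\in\mathcal F$. Any $f\in C^r(\Gamma_\theta\backslash G)$ is the sum of the $\Gamma_\theta$-translates of the function $\chi f/\sum_{\gamma\in\Gamma_\theta}\chi\circ\gamma$. By a partition of unity and Fourier series in three-dimensional charts, this function can be written as $\sum_lb_l\Psi_l$ with $\sup_l|b_l|\lesssim\Vert f\Vert_{C^r}$. Here $\{\Psi_l\}$ is a fixed sequence of smooth functions with a common compact support, and $\sum_l\Vert\Psi_l\Vert_{C^{r_0}}<\infty$. The sum $\sum_lC_{\Psi_l}(\theta)$ is then finite for almost every $\theta\in O$, and the theorem holds for these $\theta$.
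\end{proof}

\section{Sparse equidistribution}\label{sec:sparse}

Let $D\ge1$ be an integer. A \emph{sampling scheme of order $D$} consists, for every $N\ge2$, of a set $\mathcal A_N$ of at most $N^D$ pairs $(t,c)\in\R^N\times\C^N$ with $\max_n|t_n|\le N^D$ and $\max_n|c_n|=1$. Put
$$
E_\beta(t,c):=\sum_{m,n\le N}\frac{|c_mc_n|}{(1+|t_m-t_n|)^\beta}\ \ge1\,.
$$

\begin{thm}\label{thm:sparse}
Fix a sampling scheme of order $D$. The following bounds hold uniformly in $N$, in $(t,c)\in\mathcal A_N$, in $x\in M$, and in $f$ of zero average for the invariant volume.
\begin{enumerate}
\item On every compact surface, for almost every time-change and all $\epsilon>0$,
$$
\Big|\sum_{n\le N}c_nf(h^\alpha_{t_n}x)\Big|\lesssim\Vert f\Vert_6\,N^\epsilon\,E_\kappa(t,c)^{1/2}\,.
$$
\item For every $\epsilon>0$ there is $r=r(\epsilon,D)$ such that, for typical surfaces,
$$
\Big|\sum_{n\le N}c_nf(h_{t_n}x)\Big|\lesssim\Vert f\Vert_{C^r}\,N^\epsilon\,E_{2\kappa}(t,c)^{1/2}\,.
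$$
\end{enumerate}
\end{thm}

We decompose $f$ into frequency bands along the flow. Take a real, even Schwartz function $\phi$ whose Fourier transform is $1$ on $[-4,4]$ and is supported in $[-8,8]$. Put $\phi_L(u):=\phi(u/L)/L$, $K_L:=\phi_L-\phi_{2L}$ and $K:=K_1$. The Fourier transform of $K$ is supported in $\{2\le|\lambda|\le8\}$. For the classical flow, every band can be rescaled to this one.

\begin{lemma}\label{lem:band}
Let $f$ have zero average, and let $f_L(y):=\int K(s)\,f(y\,n(s)a(1/L))\,ds$. Then
$$
\Vert f_L\Vert_{C^r}\lesssim\min\{L,\ L^{-\kappa}\log(2+L)\}\,\Vert f\Vert_{C^{2r+4}}\,.
$$
\end{lemma}

\begin{proof}
A left-invariant derivative in $y$ acts on $f$ as a combination of $LU$, $X$ and $L^{-1}V$, with coefficients polynomial in $s$. The field $LU$ acts as $\partial_s$, so it can be removed by integration by parts. Thus a derivative of $f_L$ of order at most $r$ is a finite sum of terms
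$$
L^{-m}\int\tilde K(s)\,(Wf)(y\,n(s)a(1/L))\,ds\,,\qquad0\le m\le r\,.
$$
Here $W$ is a monomial in $X,V$ of degree at most $r$, and $\tilde K$ is a Schwartz function, independent of $L$, with Fourier support in $\{2\le|\lambda|\le8\}$. For $L\ge1$ we integrate by parts and apply (\ref{eq:burger}) to $Wf$. For $L<1$ we write $\tilde K$ as the derivative of order $r+1$ of a Schwartz function, and integration by parts gains a factor $L^{r+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sparse}]
Normalize $f$ in the relevant norm, and let $N$ be large. Put $\mathsf f(u):=f(h_u^\alpha x)$, with $\alpha=1$ in case (2). This function is Lipschitz, and by (\ref{eq:change}) its integrals over intervals satisfy (\ref{eq:burger}). Hence $\mathsf f=\sum_L\mathsf f*K_L$, with $L$ running over $2^\Z$, and
$$
\Vert\mathsf f*K_L\Vert_\infty\lesssim\min\{L,\ L^{-\kappa}\log(2+L)\}\,.
$$
The values of $L$ outside $[1/N,N^{2/\kappa}]$ thus contribute $O(1)$. There remain $O(\log N)$ sums $\Sigma_L:=\sum_nc_n\,(\mathsf f*K_L)(t_n)$.

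\emph{Case (1).} Let $w(u):=\sum_nc_nK_L(u-t_n)$ and $F=\alpha f$. By (\ref{eq:change}),
$$
\Sigma_L=\int_\R F(h_tx)\,w(\tau(x,t))\,dt\,.
$$
Take $T=N^{D'}$, for a large fixed integer $D'$. The functions $w$ are $(T,L)$-weights, and there are at most $T$ of them. They form a family of weights, empty for the other values of $T$. The range $|t|>T$ contributes $O(NL/T)=O(1)$. By Lemma~\ref{lem:uniform} it suffices to bound $Q_A(w,[-T,T])$.

Let $F$, $x$, $\alpha$ and $J'$ be as in the definition of $Q_A$, and let $\ell=\ell_L$. Define $u_n$ by $\tau(x,u_n)=t_n$. The function $k_n(t):=K_L(\tau(x,t)-t_n)$ satisfies
$$
|k_n(t)|+L\,|k_n'(t)|\lesssim L^{-1}(1+|t-u_n|/L)^{-4}\,.
$$
The integral of $F(h_tx)$ over an interval of length at most $L$ is $O(L\,\ell^{-\kappa/2}\log N)$. This follows from (\ref{eq:burger}) for $L\ge1$, and it is trivial for $L<1$. We cut $I\cap J'$ at the points of $L\Z$ and integrate by parts on each piece. Since $L\le\ell$, we get
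$$
|Y(I\cap J')|\lesssim\ell^{-\kappa/2}\log N\,\sum_n|c_n|\,\big(1+\mathrm{dist}(u_n,I)/\ell\big)^{-2}\,.
$$
We square this bound and sum over $I$, using $|u_m-u_n|\ge|t_m-t_n|/A$:
$$
Q_A(w,[-T,T])^2\lesssim1+\log^2N\sum_{m,n}\frac{|c_mc_n|\,\ell^{-\kappa}}{(1+|t_m-t_n|/\ell)^2}\lesssim E_\kappa(t,c)\,\log^2N\,.
$$
The last step uses the inequality
\begin{equation}\label{eq:elem}
\ell^{-\beta}(1+u/\ell)^{-2}\le(1+u)^{-\beta}\qquad(\ell\ge1,\ u\ge0,\ 0<\beta\le1)\,.
\end{equation}

\emph{Case (2).} Take a real, even Schwartz function $K^*$ whose Fourier transform is $1$ on $\{2\le|\lambda|\le8\}$ and is supported in $\{1\le|\lambda|\le16\}$. Then $K*K^*=K$. With $y=x\,a(L)$ we have
$$
\Sigma_L=\sum_nc_nf_L(h_{t_n/L}\,y)=\int_\R f_L(h_ty)\,w(t)\,dt\,,\qquad w(t):=\sum_nc_nK^*(t-t_n/L)\,.
$$
Take $T=N^{D+2}$, and consider these functions $w$ for all $(t,c)\in\mathcal A_N$ and all dyadic $L\in[1/N,2^N]$. Up to a constant factor, they form a family of $(T,1)$-weights which does not depend on the surface. We apply Theorem~\ref{thm:cl} to this family, with $\epsilon/(2D+4)$ in place of $\epsilon$, and call $r'$ the resulting order of smoothness. The range $|t|>T$ contributes $O(\Vert f_L\Vert_\infty)$. Hence
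$$
|\Sigma_L|^2\lesssim N^\epsilon\,\Vert f_L\Vert_{C^{r'}}^2\sum_{m,n}\frac{|c_mc_n|}{(1+|t_m-t_n|/L)^2}\,.
$$
Let $r=2r'+4$. By Lemma~\ref{lem:band}, together with (\ref{eq:elem}) when $L\ge1$, the right-hand side is $O(N^\epsilon E_{2\kappa}(t,c)\log^2N)$.
\end{proof}

\begin{cor}\label{cor}
Let $p_n$ be the $n$-th prime. Let $t_n$ be $P(n)$ or $P(p_n)$, for a real polynomial $P$ of degree $d\ge1$, or let $t_n=n^d$ for a real $d>0$. Let $f$ be smooth and of zero average for the invariant volume.
\begin{enumerate}
\item On every compact surface, for almost every time-change, for all these sequences and all $\epsilon>0$,
$$
\sup_{x\in M}\Big|\sum_{n\le N}f(h^\alpha_{t_n}x)\Big|\lesssim N^{\frac12+\epsilon}+N^{1-\frac{\kappa d}2+\epsilon}\,.
$$
In particular, every orbit equidistributes along each of these sequences.
\item Given $\epsilon>0$ and $d_0\ge1$, for typical surfaces and all these sequences with $d\le d_0$,
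$$
\sup_{x\in M}\Big|\sum_{n\le N}f(h_{t_n}x)\Big|\lesssim N^{\frac12+\epsilon}+N^{1-\kappa d+\epsilon}\,.
$$
\end{enumerate}
\end{cor}

\begin{proof}
By countable intersection, in case (1) too we may assume that $d\le d_0$, with $d_0$ an integer. Consider the polynomials of degree at most $d_0$ with coefficients in $N^{-2d_0-2}\Z\cap[-N,N]$, and the exponents in $N^{-d_0-2}\Z\cap(0,d_0]$. The corresponding sequences, with $c_n=1$, form a sampling scheme whose order depends only on $d_0$. For large $N$, the first $N$ terms of a given sequence are within $1/N$ of a member of the scheme. Such a perturbation changes the sum by $O(\Vert f\Vert_{C^1})$, and it changes $E_\beta$ by a bounded factor.

For all large $n$ and all $m<n$ we have $|t_n-t_m|\gtrsim(n-m)\,n^{d-1}$. For $0<\beta\le1$ this gives $E_\beta\lesssim(N+N^{2-\beta d})\log^2N$, and Theorem~\ref{thm:sparse} applies.
\end{proof}

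For the primes, part (2) gives the exponent $(1+\nu_0)/2+\epsilon$. Up to $\epsilon$, this is the exponent (\ref{eq:burger}) for continuous time. By \cite{AM}, $\nu_0$ tends to $0$ in Weil--Petersson probability as $\mathbf g\to\infty$. So for every $\epsilon>0$, with probability tending to $1$, the sums $\sum_{p\le N}f(h_px)$ are $O(N^{1/2+\epsilon})$ along every orbit.

\begin{thebibliography}{99}

\bibitem{AB} L.~Ahlfors and L.~Bers, \emph{Riemann's mapping theorem for variable metrics}, Ann. of Math. 72 (1960).

\bibitem{AM} N.~Anantharaman and L.~Monk, \emph{Friedman--Ramanujan functions in random hyperbolic geometry and application to spectral gaps II}, arXiv:2502.12268.

\bibitem{Be} S.~M.~Berman, \emph{Local nondeterminism and local times of Gaussian processes}, Indiana Univ. Math. J. 23 (1973).

\bibitem{Bo} J.~Bourgain, \emph{Pointwise ergodic theorems for arithmetic sets}, Publ. Math. IH\'ES 69 (1989).

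\bibitem{BD} J.~Bourgain and C.~Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015).

\bibitem{BuFo} A.~Bufetov and G.~Forni, \emph{Limit theorems for horocycle flows}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem{Bur} M.~Burger, \emph{Horocycle flow on geometrically finite surfaces}, Duke Math. J. 61 (1990).

\bibitem{FFK} B.~Fayad, G.~Forni and A.~Kanigowski, \emph{Lebesgue spectrum of countable multiplicity for conservative flows on the torus}, J. Amer. Math. Soc. 34 (2021).

\bibitem{FlaFo} L.~Flaminio and G.~Forni, \emph{Invariant distributions and time averages for horocycle flows}, Duke Math. J. 119 (2003).

\bibitem{FFT} L.~Flaminio, G.~Forni and J.~Tanis, \emph{Effective equidistribution of twisted horocycle flows and horocycle maps}, Geom. Funct. Anal. 26 (2016).

\bibitem{FKR} G.~Forni, A.~Kanigowski and M.~Radziwi\l\l, \emph{Horocycle flows at product of two primes}, arXiv:2409.16687.

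\bibitem{FU} G.~Forni and C.~Ulcigrai, \emph{Time-changes of horocycle flows}, J. Mod. Dyn. 6 (2012).

\bibitem{Fu} H.~Furstenberg, \emph{The unique ergodicity of the horocycle flow}, Lecture Notes in Math. 318, Springer, 1973.

\bibitem{GG} L.~Galeati and M.~Gubinelli, \emph{Prevalence of $\rho$-irregularity and related properties}, Ann. Inst. H. Poincar\'e Probab. Statist. 60 (2024).

\bibitem{Hu} J.~H.~Hubbard, \emph{Teichm\"uller theory and applications to geometry, topology, and dynamics}, Vol.~1, Matrix Editions, 2006.

\bibitem{HSY} B.~Hunt, T.~Sauer and J.~Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992).

\bibitem{Ka} J.-P.~Kahane, \emph{Some random series of functions}, 2nd ed., Cambridge Univ. Press, 1985.

\bibitem{KR} A.~Kanigowski and M.~Radziwi\l\l, \emph{Density of orbits of horocycle flows at sub-quadratic polynomial times}, arXiv:2510.21964.

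\bibitem{Ma} B.~Marcus, \emph{Ergodic properties of horocycle flows for surfaces of negative curvature}, Ann. of Math. 105 (1977).

\bibitem{Mar} G.~Margulis, \emph{Problems and conjectures in rigidity theory}, in Mathematics: frontiers and perspectives, Amer. Math. Soc., 2000.

\bibitem{Mi} M.~Mirzakhani, \emph{Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus}, J. Differential Geom. 94 (2013).

\bibitem{MT} L.~Monk and J.~Thomas, \emph{The tangle-free hypothesis on random hyperbolic surfaces}, Int. Math. Res. Not. (2022).

\bibitem{Pa} O.~S.~Parasyuk, \emph{Flows of horocycles on surfaces of constant negative curvature}, Uspekhi Mat. Nauk 8 (1953).

\bibitem{PS} M.~Pramanik and A.~Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. 129 (2007).

\bibitem{Ra} M.~Ratner, \emph{The rate of mixing for geodesic and horocycle flows}, Ergodic Theory Dynam. Systems 7 (1987).

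\bibitem{Rav} D.~Ravotti, \emph{Asymptotics and limit theorems for horocycle ergodic integrals \`a la Ratner} (with an appendix by E.~Corso), J. \'Ec. polytech. Math. 10 (2023).

\bibitem{SU} P.~Sarnak and A.~Ubis, \emph{The horocycle flow at prime times}, J. Math. Pures Appl. 103 (2015).

\bibitem{Sh} N.~Shah, \emph{Limit distributions of polynomial trajectories on homogeneous spaces}, Duke Math. J. 75 (1994).

\bibitem{TV} J.~Tanis and P.~Vishe, \emph{Uniform bounds for period integrals and sparse equidistribution}, Int. Math. Res. Not. (2015).

\bibitem{Ve} A.~Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. 172 (2010).

\bibitem{Ze} S.~Zelditch, \emph{Kuznecov sum formulae and Szeg\H{o} limit formulae on manifolds}, Comm. Partial Differential Equations 17 (1992).

\end{thebibliography}

\end{document}
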